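\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\dom}{\partial\Omega}
\newcommand{\Nt}{\widetilde N}
\newcommand{\sg}{\sim_{\G}}
\newcommand{\sF}{\sim_{\F}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title[A necessary and sufficient Carleson condition]{A necessary and sufficient Carleson condition for the Regularity problem and the planar Neumann problem}
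\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study operators $\LL=\div(A\nabla\cdot)$ with real, bounded, measurable, elliptic coefficients in a chord-arc domain in $\R^n$, for instance above a Lipschitz graph. A Carleson condition on the oscillation of $A$ is known to be sufficient for $L^p$ solvability of the Regularity problem for some $p>1$, but it is far from necessary.

We give a weaker Carleson condition which is both necessary and sufficient. In simply connected planar domains the same condition characterizes solvability of the Neumann problem. In both cases the range of $p$ is exactly dual to that of a Dirichlet problem.

The condition holds when $A$ is the sum of a matrix with Carleson mean oscillation and an arbitrary bounded matrix with divergence free columns. For this class and $n\ge3$ we also show that the $L^{p'}$ Dirichlet problem for $\LL^*$ implies the $L^p$ Regularity problem for $\LL$ in bounded corkscrew domains with uniformly rectifiable boundary.
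\end{abstract}

\maketitle

\section{Introduction}

This paper determines the real elliptic operators $\LL=\div(A\nabla\cdot)$ for which the Regularity problem, and in the plane the Neumann problem, can be solved in some $L^p$. The matrix $A$ is measurable in a domain $\Omega\subset\R^n$, need not be symmetric, and satisfies
\begin{equation}\label{ell}
A(X)\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A(X)\xi|\le\Lambda|\xi|.
\end{equation}
Write $\delta(X)=\dist(X,\dom)$. Much of the existing theory assumes that
\begin{equation}\label{DKP}
\delta(X)^{-1}\sup_{Y,Z\in B(X,\delta(X)/2)}|A(Y)-A(Z)|^2\,dX\quad\text{is a Carleson measure.}
\end{equation}

For this class in Lipschitz domains, solvability of the Dirichlet problem in some $L^q$ goes back to Kenig and Pipher \cite{KP01}. The Regularity and Neumann problems were solved in \cite{DPR} when the Carleson norm and the Lipschitz constant are small. Dindo\v s, Hofmann and Pipher \cite[Theorem 1.1]{DHP} removed the smallness above a Lipschitz graph. They solved the Regularity problem in all dimensions and the Neumann problem for $n=2$, each in the range dual to that of a Dirichlet problem. Independently, Mourgoglou, Poggi and Tolsa \cite{MPT} obtained the duality for the Regularity problem in bounded corkscrew domains with uniformly rectifiable boundary, $n\ge3$. In the half-space, Feneuil \cite{F} relaxed \eqref{DKP} to the requirement that
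\begin{equation}\label{wDKP}
\delta(X)^{-1}\Big(\inf_{A'\text{ constant}}\fint_{B(X,\delta(X)/2)}|A-A'|^2\Big)\,dX\quad\text{is a Carleson measure.}
\end{equation}
Recently Mourgoglou \cite{M} showed that for $n\ge3$ the Neumann problem can fail for every $p$ under \eqref{DKP}.

These conditions are not necessary, as $t$-independent operators show \cite{HKMP,KR}. For a general operator, the $L^p$ Regularity problem implies the $L^{p'}$ Dirichlet problem for $\LL^*$ \cite{KP93}. If the latter is solvable, then the Regularity problem is solvable either in $L^p$ or for no exponent at all \cite{S,DK}. We find the Carleson condition that decides between these alternatives.

Let $\sigma$ be surface measure and $\D$ a system of dyadic cubes on $\dom$. For $Q\in\D$ let $\ell(Q)$ be its size, $\hat Q$ its parent, and $B_Q$ the concentric ball of radius $K\ell(Q)$, where $K$ is a fixed large constant. For a ball $B$ of radius $r$ put
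$$\|F\|_B=\Big(r^{-n}\int_{\Omega\cap B}|F|^2\Big)^{1/2},\qquad \|F\|_Q=\|F\|_{B_Q}.$$
A sequence $\beta_Q\ge0$ is \emph{Carleson} if $\sum_{Q\subset R}\beta_Q^2\sigma(Q)\le C\sigma(R)$ for all $R\in\D$. A family of functions or vector fields $F_Q\in L^2(\Omega\cap B_Q)$ is \emph{slowly varying} if $\|F_Q\|_Q$ is bounded and $\|F_Q-F_{\hat Q}\|_Q$ is Carleson. We use two closed subspaces of $L^2(\Omega\cap B_Q;\R^n)$:
\begin{align*}
\G_Q&=\{\nabla w:\ w\in W^{1,2}(\Omega\cap B_Q),\ w=0\text{ on }\dom\cap B_Q\},\\
\F_Q&=\Big\{F:\ \int_\Omega F\cdot\nabla\varphi=0\text{ for all }\varphi\in\Lip_c(B_Q)\Big\}.
\end{align*}
Thus $\F_Q$ consists of the divergence free fields with no flux through $\dom$. We write $F_Q\sg F_Q'$ if the distances from $F_Q-F_Q'$ to $\G_Q$, in the norms $\|\cdot\|_Q$, form a Carleson sequence. The relation $\sF$ is defined in the same way.

\begin{definition}\label{defC}
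A corrector for $\xi\in\R^n$ is a slowly varying family of vector fields $E_Q$ such that
$$E_Q\sg\xi\qquad\text{and}\qquad AE_Q\sF\xi .$$
The matrix $A$ satisfies condition {\rm(C)} if each of the $n$ coordinate vectors has a corrector.
\end{definition}

Informally, (C) says that at every scale $\LL$ can reproduce the Cauchy data that linear functions have for the Laplacian, up to Carleson errors. No exponent $p$ appears, and the $E_Q$ need not solve any equation.

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$, $n\ge2$, be a chord-arc domain which is bounded or has unbounded boundary, and let $A$ be real and satisfy \eqref{ell}. The following are equivalent.
\begin{enumerate}
\item[(a)] $A$ satisfies {\rm(C)}.
\item[(b)] The $L^p$ Regularity problem for $\LL$ is solvable for some $p>1$.
\end{enumerate}
When they hold, there is $p_{reg}\in(1,\infty]$ such that the $L^p$ Regularity problem for $\LL$ and the $L^{p'}$ Dirichlet problem for $\LL^*$ are each solvable exactly for $1<p<p_{reg}$.

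Suppose also that $n=2$ and that $\Omega$ is the image of a half-plane or a disc under a bi-Lipschitz map of $\R^2$. Let $\LL_1$ be the operator with matrix $A/\det A$. Then {\rm(a)} is equivalent to each of the following.
\begin{enumerate}
\item[(c)] The $L^p$ Neumann problem for $\LL$ is solvable for some $p>1$.
\item[(d)] The $L^q$ Dirichlet problems for $\LL^*$ and $\LL_1$ are solvable for some $q<\infty$.
\end{enumerate}
When they hold, there is $p_{neum}\in(1,\infty]$ such that the $L^p$ Neumann problem for $\LL$ and the $L^{p'}$ Dirichlet problem for $\LL_1$ are each solvable exactly for $1<p<p_{neum}$.
\end{theorem}

Taking the $E_Q$ to be constant vectors already gives a new explicit class: the oscillation of $A$ need only be tested against gradients.

\begin{theorem}\label{explicit}
Let $\Omega$ and $A$ be as in the first part of Theorem \ref{main}. Suppose that, for some bounded family of constant matrices $A_Q$, the sequence
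\begin{equation}\label{gam}
\gamma_Q=\sup\Big\{\ell(Q)^{-n}\Big|\int_\Omega(A-A_Q)^t\nabla\varphi\Big|:\ \varphi\in\Lip_c(B_Q),\ \|\nabla\varphi\|_Q\le1\Big\}
\end{equation}
is Carleson. Then $A$ satisfies {\rm(C)}. This applies whenever
\begin{equation}\label{sum}
\begin{gathered}
A=A_0+A_1\ \text{ with $A_0$, $A_1$ bounded,}\\
\text{the columns of $A_0$ divergence free in $\Omega$, and $A_1$ satisfying \eqref{wDKP}.}
\end{gathered}
\end{equation}
\end{theorem}

The case $A_0=0$ of these two theorems contains \cite[Theorem 1.1]{DHP} and the half-space theorem of \cite{F}. The matrix $A_0$ may oscillate by a fixed amount on every Whitney ball. For example, \eqref{sum} holds for $A=\operatorname{diag}(a_1,\dots,a_n)$ if each $a_j$ is measurable and independent of the $j$th variable. It also holds for the cofactor matrix of the Hessian of a uniformly convex $C^{1,1}$ function. By \cite{M}, (a) does not imply (c) when $n\ge3$.

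Our proof of Theorem \ref{main} uses Harnack chains, and we do not obtain a necessary and sufficient condition without them. For the class \eqref{sum} they can be dispensed with, which extends the Regularity theorem of \cite{MPT} in its own geometric setting.

\begin{theorem}\label{UR}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain with the corkscrew condition and uniformly rectifiable boundary. Let $A$ be real and satisfy \eqref{ell} and \eqref{sum}, and let $1<p<\infty$. If the $L^{p'}$ Dirichlet problem for $\LL^*$ is solvable, then so is the $L^p$ Regularity problem for $\LL$.
\end{theorem}

Under (C) there is no nearby good operator to perturb from. Instead we subtract correctors from a solution until it vanishes on the boundary, and divide by the Green function. The boundary Harnack principle makes the quotient almost constant, and conservation of flux turns these constants into a martingale. Sections \ref{s3} and \ref{s4} prove that (a) and (b) are equivalent, and Section \ref{s5} treats $n=2$. Theorems \ref{explicit} and \ref{UR} are proved in Sections \ref{s6} and \ref{s7}.

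Several ideas are borrowed. Testing $A$ on pairs $(E,AE)$ comes from homogenization \cite{MuT}. The route to $A_\infty$ through the Green function and the criterion of \cite{FKP,Bu} was taken for \eqref{wDKP} in \cite{DLM,BTZ}, and Lemma \ref{cubes} is related to the use of $\alpha$-numbers in \cite{O}. The martingale estimate in Proposition \ref{local} is a form of Pereyra's theorem on resolvents of paraproducts \cite{P}. The conjugation in Section \ref{s5} is that of \cite{KR,DHP}, and Section \ref{s7} follows the scheme of \cite{MT,MPT}.

\section{Background and definitions}\label{s2}

We write $d=n-1$ and $\Delta(x,r)=B(x,r)\cap\dom$. The uncentered maximal operator on $\dom$ is $M$, and $M_sh=(M|h|^s)^{1/s}$. Until Section \ref{s7}, $\Omega$ is as in Theorem \ref{main}. That is, it has interior and exterior corkscrews and Harnack chains, and $\sigma(\Delta(x,r))\approx r^d$ for $r<\diam\dom$. Implicit constants depend only on $n,\lambda,\Lambda,K$, the geometric constants, the exponents, and the constants in the hypotheses.

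Let $N$ be the nontangential maximal operator for the cones $\Gamma(x)=\{X\in\Omega:|X-x|\le2\delta(X)\}$, and let
$$\Nt(F)(x)=\sup_{X\in\Gamma(x)}\Big(\fint_{B(X,\delta(X)/2)}|F|^2\Big)^{1/2}.$$

\begin{definition}
For $f\in\Lip_c(\dom)$ let $u$ be the energy solution of $\LL u=0$ with boundary values $f$. The $L^p$ Dirichlet problem is solvable, written $(D)_p$, if $\|N(u)\|_p\lesssim\|f\|_p$. The $L^p$ Regularity problem is solvable, written $(R)_p$, if $\|\Nt(\nabla u)\|_p\lesssim\|G\|_p$ whenever $G\ge0$ satisfies
\begin{equation}\label{haj}
|f(x)-f(y)|\le|x-y|(G(x)+G(y))\quad\text{for a.e. }x,y\in\dom.
\end{equation}
The $L^p$ Neumann problem is solvable, written $(N)_p$, if $\|\Nt(\nabla u)\|_p\lesssim\|h\|_p$ for the energy solution with conormal derivative $h$, for all bounded compactly supported $h$ of mean zero.
\end{definition}

On a Lipschitz graph or a chord-arc curve, $\inf\|G\|_p\approx\|\nabla_Tf\|_p$. By density these definitions then agree with those of \cite{DHP}.

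\subsection*{Cubes}
We use the cubes of \cite{Ch,DS}. Each generation $\D_k$ is a partition of $\dom$. A cube $Q\in\D_k$ has $\ell(Q)=2^{-k}$ and $\Delta(x_Q,c\ell(Q))\subset Q\subset B(x_Q,C_0\ell(Q))$, with $C_0\ge1$. For cubes, $R\subset Q$ means that $R$ is $Q$ or a descendant of $Q$. For some $\kappa>0$,
\begin{equation}\label{thin}
\sigma\{x:\dist(x,Q)+\dist(x,\dom\setminus Q)\le\tau\ell(Q)\}\lesssim\tau^\kappa\sigma(Q),\qquad0<\tau<1.
\end{equation}
Put $B'_Q=B(x_Q,20C_0\ell(Q))$. We allow any $K\gg C_0$ large enough for \eqref{BH} below. Then $B'_Q\subset B'_{\hat Q}$ and $B_Q\subset B_{\hat Q}$. If $\Omega$ is bounded we keep only the cubes with $K\ell(Q)\le c\diam\Omega$, for a small $c$, and read $F_{\hat Q}=0$ in the top generation.

A \emph{bump for $Q$} is a function in $\Lip_c(B'_Q)$ with Lipschitz constant at most $1/\ell(Q)$. Fix $0\le\eta_Q\le1$, supported in $B(x_Q,2C_0\ell(Q))$, with $|\nabla\eta_Q|\lesssim1/\ell(Q)$, $\eta_Q\gtrsim1$ on $Q$, and $\sum_{Q\in\D_k}\eta_Q=1$ on $\dom$.

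Fix also Whitney cubes $W$ of $\Omega$ with $\diam W\le10^{-3}\dist(W,\dom)$, and a partition of unity $\psi_W$ subordinate to $W^*=\frac98W$. Let $Q(W)\in\D$ contain a boundary point nearest to $W$ and satisfy $\ell(Q(W))/2<\dist(W,\dom)\le\ell(Q(W))$. It is undefined for at most boundedly many $W$.

A family of dyadic cubes is \emph{exceptional} if its indicator sequence is Carleson. A statement holds for \emph{most} cubes if it holds outside such a family. If $\beta$ is Carleson and $\epsilon>0$, then $\beta_Q\le\epsilon$ for most $Q$. Changing a bounded family $F_Q$ to $0$ on an exceptional family affects neither slow variation nor the relations $\sg$ and $\sF$. So we only need to define such families for most cubes.

\subsection*{Flux}
For a field $F$ and a linear functional $\nu$ set
$$\langle\nu_F,\varphi\rangle=-\int_\Omega F\cdot\nabla\varphi,\qquad
[\nu]_Q=\sup\big\{(K\ell(Q))^{-n}|\langle\nu,\varphi\rangle|:\varphi\in\Lip_c(B_Q),\ \|\nabla\varphi\|_Q\le1\big\}.$$
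Then $[\nu_F]_Q$ is the distance from $F$ to $\F_Q$, and $|\langle\nu,\varphi\rangle|\lesssim[\nu]_Q\sigma(Q)$ for every bump for $Q$. If $\div F=0$, then $\langle\nu_F,\varphi\rangle$ depends only on $\varphi|_{\dom}$.

\subsection*{Known estimates}
The following facts are standard; see \cite{CFMS,JK,K,DFM,DaiFM}. For $\varphi\in\Lip_c(B_Q)$,
\begin{equation}\label{trace}
\frac1{\ell(Q)}\int|\varphi|^2d\sigma+\iint\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^n}\,d\sigma\,d\sigma\lesssim\int_\Omega|\nabla\varphi|^2.
\end{equation}
Let $B=B(x,r)$ with $x\in\dom$ and $r\le c\diam\Omega$. For Lipschitz $\varphi$ there is a constant $\varphi_B$ with
\begin{equation}\label{poinc}
\frac1{r^2}\int_{\Omega\cap B}|\varphi-\varphi_B|^2+\frac1r\int_B|\varphi-\varphi_B|^2d\sigma\lesssim\int_{\Omega\cap C_1B}|\nabla\varphi|^2 .
\end{equation}
If $\LL u=0$ in $\Omega\cap2B$ and $u=f$ on $\dom\cap2B$, where $f$ is Lipschitz on $\R^n$, then the Caccioppoli, Moser and Poincar\'e inequalities for $u-f$ give
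\begin{equation}\label{moser}
\|\nabla u\|_B+\frac1r\sup_{\Omega\cap B}|u-f|\lesssim\Lip f+r^{-n}\int_{\Omega\cap2B}|\nabla u|.
\end{equation}

Let $g$ be the Green function of $\LL$ with pole at infinity or, if $\Omega$ is bounded, at a point $X_0$ with $\delta(X_0)\approx\diam\Omega$. Its flux $\omega=\nu_{A\nabla g}$ through $\dom$ is the elliptic measure of $\LL^*$ with the same pole. This measure is doubling, and
\begin{equation}\label{CFMS}
\|\nabla g\|_B\lesssim\frac1r\sup_{\Omega\cap B}g\approx\frac{\omega(B)}{\sigma(B)} .
\end{equation}
The problem $(D)_{p'}$ for $\LL^*$ is solvable if and only if $\omega\in RH_p$, meaning that $\omega\ll\sigma$ and the density satisfies the reverse H\"older inequality with exponent $p$. These $p$ form an open interval with left endpoint $1$, which is nonempty exactly when $\omega\in A_\infty$. We write
$$\theta_Q=\omega(Q)/\sigma(Q).$$
By \eqref{moser}, \eqref{CFMS} and the boundary Harnack principle, there is $\alpha>0$ with the following property. If $\LL z=0$ in $\Omega\cap B_P$ and $z=0$ on $\dom\cap B_P$, then for $Q\subset P$
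\begin{equation}\label{BH}
\sup_{\Omega\cap B'_P}\frac{|z|}g\lesssim\frac{\|\nabla z\|_P}{\theta_P},\qquad
\mathop{\osc}_{\Omega\cap B'_Q}\frac zg\lesssim\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{\alpha}\frac{\|\nabla z\|_P}{\theta_P}.
\end{equation}
A nonnegative solution vanishing on the boundary extends by zero to a subsolution, so its flux is a nonnegative measure. Hence, for $z$ as above,
\begin{equation}\label{pos}
c_1g\le z\le c_2g\ \text{ in }\Omega\cap B'_Q\quad\Longrightarrow\quad c_1\omega\le\nu_{A\nabla z}\le c_2\omega\ \text{ in }B'_Q.
\end{equation}

\subsection*{Four lemmas}
Write $R\prec Q$ if $\ell(R)\le C\ell(Q)$ and $\dist(R,Q)\le C\ell(Q)$. The constant $C$ is chosen large enough for each application.

\begin{lemma}\label{chain}
If $\beta$ is Carleson, then so is
$$\beta^\#_Q=\Big(\sum_{R\prec Q}\frac{\ell(R)^n}{\ell(Q)^n}\Big(\sum_{P:\,R\subset P\prec Q}\beta_P\Big)^2\Big)^{1/2}.$$
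\end{lemma}

\begin{proof}
The inner square is at most $C\sum_P(\ell(P)/\ell(R))^{1/2}\beta_P^2$, and $\sum_{R\subset P}\ell(R)^{n-1/2}\lesssim\ell(P)^{n-1/2}$. Thus $(\beta_Q^\#)^2\sigma(Q)\lesssim\sum_{P\prec Q}\frac{\ell(P)}{\ell(Q)}\beta_P^2\sigma(P)$. Now sum in $Q$, using $\sum_{Q:P\prec Q}\ell(P)/\ell(Q)\lesssim1$.
\end{proof}

Put $\M^\rho F(x)=\sup_{r\le\rho}\|F\|_{B(x,r)}$. For a function $h$ on $\dom$, $h_Q$ denotes its $\sigma$-average on $Q$.

\begin{lemma}\label{flux}
{\rm(a)} Let $B$ have radius $\rho$ and center on $\dom$. If $F$ is divergence free in $\Omega\cap2B$ and $\M^\rho F\in L^1(B\cap\dom)$, then $\nu_F=h\sigma$ in $B$, with $|h|\lesssim\M^\rho F$.

{\rm(b)} If $\|h\|_\infty\le1$, then $h_Q$ is slowly varying and $[(h-h_Q)\sigma]_Q$ is Carleson.
\end{lemma}

\begin{proof}
(a) For $\varphi\in\Lip_c(B)$ and $R\in\D_k$ with $k$ large,
$$|\langle\nu_F,\varphi\eta_R\rangle|\lesssim\sigma(R)\inf_R\M^\rho F\,\Big(\sup_{B'_R}|\varphi|+2^{-k}\Lip\varphi\Big).$$
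Summing in $R$ and letting $k\to\infty$ gives $|\langle\nu_F,\varphi\rangle|\lesssim\int|\varphi|\,\M^\rho F\,d\sigma$.

(b) The sequence $t_R=|h_R-h_{\hat R}|$ is Carleson by orthogonality. Let $t'_Q=\max|h_{Q'}-h_Q|$, taken over the cubes $Q'$ of the generation of $Q$ that meet $B_Q$. We check that $t'$ is Carleson on a given cube $R_0$; for this purpose replace $t_R$ by $1$ when $\ell(R)=\ell(R_0)$. For $Q\subset R_0$ we have $|h_{Q'}-h_Q|\le\sum t_R$, the sum being over the $R$ with $\ell(R)\le\ell(R_0)$ that contain exactly one of $Q,Q'$. By \eqref{thin}, the cubes $Q$ of size $2^{-j}\ell(R)$ for which a given $R$ occurs have total measure $\lesssim2^{-j\kappa}\sigma(R)$. Cauchy--Schwarz with weights $2^{j\kappa/2}$ gives
$$\sum_{Q\subset R_0}(t_Q')^2\sigma(Q)\lesssim\sum_{R\prec R_0}t_R^2\sigma(R)\lesssim\sigma(R_0).$$
For $\varphi\in\Lip_c(B_Q)$, martingale expansion on each $Q'$ gives
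$$\int(h-h_Q)\varphi\,d\sigma=\sum_{Q'}\Big((h_{Q'}-h_Q)\int_{Q'}\varphi\,d\sigma+\sum_{R\subsetneq Q'}(h_R-h_{\hat R})(\varphi_R-\varphi_{\hat R})\sigma(R)\Big).$$
The sum $\sum_R|\varphi_R-\varphi_{\hat R}|^2\sigma(R)/\ell(R)$ is controlled by the double integral in \eqref{trace}. Therefore $[(h-h_Q)\sigma]_Q\lesssim t'_Q+t_Q^\#$.
\end{proof}

In particular, for constant $\xi$ we have $\nu_\xi=(\xi\cdot\mathbf N)\sigma$, where the bounded field $\mathbf N$ is the inner normal. The next lemma contains all the geometry needed for Theorem \ref{main}.

\begin{lemma}\label{geom}
There are slowly varying families of constant vectors $n_Q$ and $m_Q$, with $|m_Q|\approx1$ for most $Q$, such that the following hold.
\begin{enumerate}
\item[(a)] $n_Q\sg0$, $m_Q\sg0$, and $[\nu_{m_Q}-\sigma]_Q$ is Carleson. Moreover $\xi\sF(\xi\cdot\mathbf N_Q)m_Q$ for all $\xi\in\R^n$.
\item[(b)] For most $Q$ there is a bump $\varphi_Q\ge0$ with $\langle\nu_{An_Q},\varphi_Q\rangle\gtrsim\sigma(Q)$.
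\item[(c)] If $f$ is $1$-Lipschitz on $\R^n$, there are slowly varying constant vectors $\xi_Q$ with $\xi_Q\sg\nabla f$ and $\xi_Q\sF0$. The bounds are independent of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For Lipschitz $h$ let $o_R(h)=\ell(R)^{-1}\inf_c\fint_{B_R}|h-c|\,d\sigma$. The function $\sum_W\psi_Wh_{Q(W)}$ has the same boundary values as $h$, and its gradient on $W$ is $O(o_{Q(W)}(h))$. Hence, for most $Q$,
\begin{equation}\label{ext}
\dist(\nabla h,\G_Q)^2\lesssim\sum_{R\prec Q}\frac{\ell(R)^n}{\ell(Q)^n}\,o_R(h)^2 .
\end{equation}

The set $\dom$ is uniformly rectifiable \cite{DJ}, and so is its bi-Lipschitz image $\{(x,f(x)):x\in\dom\}\subset\R^{n+1}$. By \cite{DS} there are $d$-planes $\Pi_Q\subset\R^{n+1}$ for which
$$\beta_Q=\ell(Q)^{-1}\Big(\fint_{B_Q}\dist((x,f(x)),\Pi_Q)^2\,d\sigma\Big)^{1/2}$$
is Carleson. Suppose $Q\subset B_P$ and $\ell(P)\approx\ell(Q)$. By Ahlfors regularity and Chebyshev's inequality, $Q$ contains $d+1$ uniformly affinely independent points whose lifts are within $C\beta_Q\ell(Q)$ of $\Pi_Q$ and within $C\beta_P\ell(Q)$ of $\Pi_P$ (see \cite[\S5]{DS}). So the angle between these planes is $O(\beta_Q+\beta_P)$. Also, when $\beta_Q$ is small, $\Pi_Q$ is the graph of an affine function over a hyperplane of $\R^n$, with bounded gradient $\xi'_Q$ parallel to that hyperplane. Put $\xi_Q'=0$ otherwise. Then
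$$o_Q(f-\xi'_Q\cdot X)\lesssim\beta_Q,\qquad|\xi'_Q-\xi'_P|\lesssim\beta_Q+\beta_P .$$
Since $o_R(f-\xi_Q'\cdot X)\lesssim\beta_R+|\xi_R'-\xi_Q'|$, chaining through the ancestors of $R$ in \eqref{ext} gives $\dist(\nabla f-\xi'_Q,\G_Q)\lesssim\beta^\#_Q$. Thus $\xi'_Q$ is slowly varying and $\xi_Q'\sg\nabla f$.

Now take $f=0$, so that we may take $\Pi_Q\subset\R^n$, and let $n_Q$ be a unit normal to $\Pi_Q$. The same argument gives $n_Q\sg0$. Fix a small $\tau>0$ and put $s(X)=n_Q\cdot(X-x_Q)/\ell(Q)$. For most $Q$, Ahlfors regularity gives $\dom\cap B'_Q\subset\{|s|\le\tau\}$. By the two corkscrew conditions, one of the caps $B_Q'\cap\{\pm s>\tau\}$ lies in $\Omega$ and the other lies outside. Orient $n_Q$ so that the upper cap lies in $\Omega$. These orientations agree for a cube and its parent when both $\beta$'s are small, so $n_Q$ is slowly varying.

Let $\zeta\ge0$ be a bump equal to $1$ on $\frac12B'_Q$. Let $\chi$ equal $1$ on $(-\infty,1]$, vanish on $[2,\infty)$, and be affine in between. For $\varphi=\zeta\,\chi(s/\tau)$, ellipticity gives
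$$-\int_\Omega An_Q\cdot\nabla\varphi\ge\frac{\lambda}{\tau\ell(Q)}\int_{\{\tau<s<2\tau\}}\zeta-C\Lambda\tau\ell(Q)^d\gtrsim\sigma(Q),$$
provided $\tau$ was chosen small. A fixed multiple of $\varphi$ is a bump, which proves (b).

The same estimate holds with $I$ in place of $A$. By Lemma \ref{flux}(b) applied to $\mathbf N$, it shows that $n_Q\cdot\mathbf N_Q\gtrsim1$ for most $Q$. Put $m_Q=n_Q/(n_Q\cdot\mathbf N_Q)$. Then (a) follows from Lemma \ref{flux}(b), and (c) holds with $\xi_Q=\xi_Q'-(\xi'_Q\cdot\mathbf N_Q)m_Q$.
\end{proof}

An \emph{atom} on $\Delta=\Delta(x_0,r)$, $r\le2\diam\Omega$, is a $1$-Lipschitz function supported in $B(x_0,r)$. The solution $u$ with this datum satisfies
\begin{equation}\label{decay}
|u(X)|\lesssim r\,(1+|X-x_0|/r)^{-(n-2+\alpha)}.
\end{equation}
Indeed $|u|\le r$. If $R=|X-x_0|\ge10r$, Green's formula and Caccioppoli's inequality bound $|u(X)|$ by $Cr^{n-1}$ times the supremum over $B(x_0,2r)$ of the Green function with pole $X$. That supremum is $\lesssim(r/R)^\alpha R^{2-n}$ by boundary H\"older continuity, after decreasing $\alpha$ if necessary. This estimate and the next lemma hold in the setting of Theorem \ref{UR} as well. Put $\Sigma_0=\Delta$ and $\Sigma_j=2^j\Delta\setminus2^{j-1}\Delta$.

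\begin{lemma}\label{atoms}
Suppose that for every atom
\begin{equation}\label{mol}
\|\Nt(\nabla u)\|_{L^q(\Sigma_j)}\lesssim2^{-j(d+\alpha)}(2^jr)^{d/q},\qquad j\ge0 .
\end{equation}
Then $(R)_p$ holds for $1<p<q$.
\end{lemma}

\begin{proof}
Let $f$ be nonconstant and let $G$ satisfy \eqref{haj}. Replacing $G$ by $M(\min(G,\Lip f))$, we may assume that $G$ is bounded, positive and lower semicontinuous, and that \eqref{haj} holds everywhere. Let $O_k=\{G>2^k\}$, and let $f_k$ be a $2^{k+1}$-Lipschitz extension of $f|_{\dom\setminus O_k}$. For large $k$, $f_k=f$ on $\dom$. If $\dom$ is unbounded, we can take $f_k=0$ for some very negative $k$. If it is bounded, let $k$ be the first index with $O_k\ne\dom$; then on $\dom=O_{k-1}$, $f_k$ is a constant plus $C2^k$ times an atom.

Split each of the finitely many later differences $f_{k+1}-f_k$ by a Whitney partition of unity on $O_k$. Up to a constant this gives a uniformly convergent expansion $f=\sum_ic_if^i$, with atoms $f^i$ on $\Delta_i$, $c_i\ge0$, and $\sum c_i\one_{\Delta_i}\lesssim G$. The corresponding solutions converge uniformly by the maximum principle. For $h\ge0$, \eqref{mol} and H\"older's inequality give
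$$\int\Nt(\nabla u)h\,d\sigma\lesssim\sum_ic_i\sigma(\Delta_i)\inf_{\Delta_i}M_{q'}h\lesssim\int G\,M_{q'}h\,d\sigma\lesssim\|G\|_p\|h\|_{p'},$$
because $q'<p'$.
\end{proof}

\section{Proof of Theorem \ref{main}: the condition is sufficient}\label{s3}

Fix $Q_0\in\D$. The \emph{initial} cubes are those $Q$ of the generation of $Q_0$ for which $B'_Q$ meets $Q_0$. There are boundedly many. Let $\D^*$ consist of them and their descendants, so that $B_Q\subset2B_{Q_0}$ for $Q\in\D^*$. In the next two lemmas, $\nu$ is a linear functional on $\Lip_c(2B_{Q_0})$ that depends only on the restriction to $\dom$.

\begin{lemma}\label{harn}
Suppose that fields $F_Q$ and numbers $\beta_Q$, $Q\in\D^*$, satisfy
\begin{equation}\label{hyp}
\|F_Q-F_{\hat Q}\|_Q+\dist(F_Q,\G_Q)+[\nu_{AF_Q}-\nu]_Q\le\beta_Q,
\end{equation}
where $F_{\hat Q}=0$ for initial $Q$. Put
\begin{equation}\label{y}
y_Q=\sum_{P\in\D^*:\,Q\subset P}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^\alpha\frac{\theta_Q}{\theta_P}\,\beta_P .
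\end{equation}
Then there are numbers $a_Q$, equal to $0$ for initial $Q$, such that
\begin{gather}
|\langle\nu-a_Q\omega,\varphi\rangle|\lesssim y_Q\sigma(Q)\quad\text{for every bump $\varphi$ for $Q$},\label{bump}\\
\|F_Q\|_{\frac12B'_Q}\lesssim\theta_Q|a_Q|+y_Q.\label{size}
\end{gather}
\end{lemma}

\begin{proof}
Choose $w$ vanishing on $\dom\cap B_Q$ with $\|\nabla w-F_Q\|_Q\le\beta_Q$. Let $z_Q$ solve $\LL z_Q=0$ with $z_Q-w\in W_0^{1,2}(\Omega\cap B_Q)$. Since $\nu$ annihilates $C_c^\infty(\Omega\cap B_Q)$, \eqref{hyp} and the energy estimate give $\|\nabla z_Q-F_Q\|_Q\lesssim\beta_Q$. Hence
$$[\nu_{A\nabla z_Q}-\nu]_Q\lesssim\beta_Q,\qquad\|\nabla(z_P-z_{\hat P})\|_P\lesssim\beta_P+\beta_{\hat P},$$
where $z_{\hat P}$ and $\beta_{\hat P}$ are read as $0$ for initial $P$. Write $z_Q=\sum_{P\supset Q}(z_P-z_{\hat P})$ and apply \eqref{BH} to each term. As $\theta_P\approx\theta_{\hat P}$, we find $a_Q$ with
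$$|z_Q/g-a_Q|\lesssim y_Q/\theta_Q\quad\text{in }\Omega\cap B'_Q .$$
For initial $Q$ this holds with $a_Q=0$. Now \eqref{pos} gives \eqref{bump}, while \eqref{CFMS} and Caccioppoli's inequality give \eqref{size}.
\end{proof}

The next step corrects the $a_Q$ to an exact martingale with respect to $\omega$.

\begin{lemma}\label{cubes}
Let $1<q<\infty$. Let $a_Q$ and $y_Q\ge0$ be any numbers satisfying \eqref{bump} on $\D^*$, with $Y=(\sum_{\D^*}y_Q^2\one_Q)^{1/2}\in L^q$. Then there are numbers $b_Q$ and $y^*_Q\ge y_Q$, for $Q\subset Q_0$, such that $b_Q\omega(Q)$ is additive over children and
\begin{equation}\label{mart}
\theta_Q|b_Q-a_Q|\lesssim y_Q^*,\qquad\theta_Q|b_Q-b_{\hat Q}|\lesssim y^*_Q+y^*_{\hat Q}\quad(Q\ne Q_0\text{ in the latter}).
\end{equation}
The function $Y^*=(\sum_{Q\subset Q_0}(y^*_Q)^2\one_Q)^{1/2}$ satisfies $\|Y^*\|_q\lesssim\|Y\|_q$. If $\nu=\sigma$ and all $y_Q\le1$, then $b_Q=1/\theta_Q$.
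\end{lemma}

\begin{proof}
Let $Q\in\D_m$, $Q\subset Q_0$. Let $\mathcal E_m(Q)$ consist of the $R\in\D_m$ for which $B'_R$ meets $Q$. For $k>m$, let $\mathcal E_k(Q)$ consist of the $R\in\D_k$ for which $B'_R$ meets both $Q$ and $\dom\setminus Q$. All these cubes lie in $\D^*$. Define
$$y_Q^*=\frac1{\sigma(Q)}\sum_{k\ge m}\ \sum_{R\in\mathcal E_k(Q)}y_R\sigma(R).$$
Let $y_k=\sum_{R\in\D_k\cap\D^*}y_R\one_R$ and $1<s<\min(q,2)$. By \eqref{thin} and H\"older's inequality, $y_Q^*\lesssim\sum_{j\ge0}2^{-j\kappa/s'}M_s(y_{m+j})$ on $Q$. The Fefferman--Stein inequality gives $\|Y^*\|_q\lesssim\|Y\|_q$. In particular each $y_Q^*$ is finite.

Suppose that the supports of $\eta_R$ and $\eta_{R'}$ meet and that $\ell(R')$ is $\ell(R)$ or $\ell(R)/2$. Testing \eqref{bump} for both cubes with $\eta_{R'}$ gives
\begin{equation}\label{nb}
|a_R-a_{R'}|\,\omega(R)\lesssim(y_R+y_{R'})\sigma(R).
\end{equation}
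For $k\ge m$ put $\phi_k=\sum_{R\in\D_k,\,R\subset Q}\eta_R$ and $a_k=\sum_{R\in\D_k\cap\D^*}a_R\eta_R$, and let
$$\nu_k(Q)=\langle\nu,\phi_k\rangle+\int a_k(\one_Q-\phi_k)\,d\omega .$$
For $k>m$ this is additive over the children of $Q$. On $\dom$, the function $\one_Q-\phi_k$ vanishes except within distance $2C_02^{-k}$ of both $Q$ and its complement. Therefore
$$\nu_{k+1}(Q)-\nu_k(Q)=\sum_{R\in\mathcal E_k(Q)}\langle\nu-a_R\omega,\eta_R(\phi_{k+1}-\phi_k)\rangle+\int(a_{k+1}-a_k)(\one_Q-\phi_{k+1})\,d\omega .$$
By \eqref{bump} and \eqref{nb}, this is at most $C\sum y_R\sigma(R)$ in absolute value, the sum being over $\mathcal E_k(Q)\cup\mathcal E_{k+1}(Q)$. Likewise
$$\nu_m(Q)-a_Q\omega(Q)=\langle\nu-a_Q\omega,\eta_Q\rangle+\int(a_m-a_Q)(\one_Q-\eta_Q)\,d\omega$$
is controlled by the sum over $\mathcal E_m(Q)$. So $b_Q=\lim_k\nu_k(Q)/\omega(Q)$ exists and satisfies the first estimate in \eqref{mart}. The second follows from the first and \eqref{nb}.

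If $\nu=\sigma$ and $y_R\le1$, testing \eqref{bump} with $\eta_R$ gives $|a_R|\omega(R)\lesssim\sigma(R)$. Then $\nu_k(Q)\to\sigma(Q)$ by \eqref{thin}.
\end{proof}

From now on assume (C). If $E_Q^j$ are correctors for the coordinate vectors and $\xi_Q$ is a slowly varying family of constant vectors, then $E_Q=\sum_j(\xi_Q)_jE^j_Q$ is slowly varying, $E_Q\sg\xi_Q$ and $AE_Q\sF\xi_Q$. We call any such family a corrector for $\xi_Q$.

\begin{proposition}\label{Ainf}
Condition {\rm(C)} implies $\omega\in A_\infty$.
\end{proposition}

\begin{proof}
Let $F_Q$ be a corrector for $m_Q$. By Lemma \ref{geom}(a), \eqref{hyp} holds with $\nu=\sigma$ and a sequence $\beta$ which is Carleson uniformly in $Q_0$. Put $\rho_Q=\theta_Q/\theta_{\hat Q}$ and $\mu=2^{-\alpha/2}$. Then $\rho_Q\ge c_0>0$, the $\sigma$-average of $\rho_Q$ over the children of any cube is $1$, and
$$y_Q=\beta_Q+\mu^2\rho_Qy_{\hat Q}\quad\text{for noninitial }Q.$$

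We first claim that, for some $\epsilon>0$, $y_P\le\epsilon$ implies $\rho_Q\le1/\mu$ for each child $Q$ of $P$. Let $R$ be $P$ or one of its children. By \eqref{thin}, on $\dom$ the function $\one_R$ lies between two functions, each $\tau^{-1}$ times a bump for $P$, whose $\sigma$-integrals are $(1+O(\tau^\kappa))\sigma(R)$. If $y_P/\tau$ is small, \eqref{bump} then shows that $a_P>0$ and $a_P\theta_R=1+O(\tau^\kappa+y_P/\tau)$. Choosing first $\tau$ and then $\epsilon$ proves the claim.

Let $s_0=\mu c_0\epsilon$. Let $\Psi(s)=s^2$ for $0\le s\le s_0$ and $\Psi(s)=2s_0s-s_0^2$ for $s\ge s_0$. This function is convex and increasing, and $\min(1,s)^2\lesssim\Psi(s)\le s^2$. For every $P\in\D^*$,
$$\sum_{\hat Q=P}\Psi(\mu\rho_Qy_P)\sigma(Q)\le\Psi(y_P)\sigma(P).$$
If $y_P\le\epsilon$, this follows from the claim. If $y_P>\epsilon$, all the arguments on the left lie where $\Psi$ is affine, so the left side equals $\Psi(\mu y_P)\sigma(P)$. By convexity,
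$$\Psi(y_Q)\le(1-\mu)^{-1}\beta_Q^2+\mu\,\Psi(\mu\rho_Qy_{\hat Q}).$$
Thus the sums $I_k=\sum_{\D_k\cap\D^*}\Psi(y_Q)\sigma(Q)$ satisfy $I_k\le\mu I_{k-1}+C\sum_{\D_k\cap\D^*}\beta_Q^2\sigma(Q)$. Summing in $k$,
$$\sum_{Q\in\D^*}\min(1,y_Q)^2\sigma(Q)\lesssim\sigma(Q_0).$$

Where $y_Q>1$, replace $(a_Q,y_Q)$ by $(0,1)$. This preserves \eqref{bump}. Lemma \ref{cubes} with $q=2$ now has $b_Q=1/\theta_Q$, and yields
$$\sum_{Q\subsetneq Q_0}(\rho_Q-1)^2\sigma(Q)\lesssim\sigma(Q_0).$$
Since $Q_0$ is arbitrary, this is the dyadic $A_\infty$ criterion of \cite{FKP,Bu}. To spell it out, let $\theta_k=\sum_{\D_k}\theta_Q\one_Q$. The inequality $\log\rho\ge(\rho-1)-C(\rho-1)^2$ for $\rho\ge c_0$ gives $\fint_{Q_0}\log\theta_k\,d\sigma\ge\log\fint_{Q_0}\theta_k\,d\sigma-C$ for all $k$ and $Q_0$. So the $\theta_k$ are dyadic $A_\infty$ weights uniformly in $k$, and they satisfy a uniform dyadic reverse H\"older inequality. Letting $k\to\infty$ and using doubling, we get $\omega\in RH_q$ for some $q>1$.
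\end{proof}

\begin{proposition}\label{local}
Assume {\rm(C)} and $\omega\in RH_q$. Let $\LL u=0$ in $\Omega\cap2B_{Q_0}$ with $\|\nabla u\|_{2B_{Q_0}}\le1$, and let $u=f$ on $\dom\cap2B_{Q_0}$, where $\Lip f\le1$. Then
$$\int_{Q_0}\big(\M^{\ell(Q_0)}\nabla u\big)^q\,d\sigma\lesssim\sigma(Q_0).$$
\end{proposition}

\begin{proof}
Let $E_Q$ be a corrector for the vectors $\xi_Q$ of Lemma \ref{geom}(c), so that $E_Q\sg\nabla f$ and $AE_Q\sF0$. Then $F_Q=\nabla u-E_Q$ and $\nu=\nu_{A\nabla u}$ satisfy \eqref{hyp} with a uniformly Carleson sequence $\beta$. Take $a_Q$ and $y_Q$ from Lemma \ref{harn}.

\emph{Step 1: $\|Y\|_q\lesssim\sigma(Q_0)^{1/q}$.} Declare the initial cubes to be stopping cubes. Given a stopping cube $S$, declare the maximal $P\subset S$ with $\theta_P<\theta_S/H$ to be stopping cubes. Their union has $\omega$-measure at most $\omega(S)/H$. As $\omega\in A_\infty$, we can fix $H$ so that it has $\sigma$-measure at most $\sigma(S)/2$. Put
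$$w_S=\sup_{Q\subset S}\frac{\theta_Q}{\theta_S}\one_Q,\qquad J_S=\Big(\sum_{P\subset S}\beta_P^2\one_P\Big)^{1/2}.$$
If $x\in Q\subset P$ and $S$ is the smallest stopping cube containing $P$, then $\theta_Q/\theta_P\le Hw_S(x)$. Young's inequality for sequences, applied to \eqref{y}, gives $Y\lesssim\sum_Sw_SJ_S$.

By the self-improvement of $RH_q$ and the maximal theorem, $w_S$ has a bounded moment on $S$ of some order greater than $q$. By the John--Nirenberg lemma, $J_S$ has bounded moments of all orders. So $\fint_S(w_SJ_S)^s\,d\sigma\lesssim1$ for some $s>q$. For $h\ge0$ it follows that
$$\int Yh\,d\sigma\lesssim\sum_S\sigma(S)\inf_SM_{s'}h\lesssim\int_{B_{Q_0}}M_{s'}h\,d\sigma\lesssim\sigma(Q_0)^{1/q}\|h\|_{q'} .$$

\emph{Step 2: the martingale.} Take $b_Q$ and $y^*_Q$ from Lemma \ref{cubes}. By Step 1, $\|Y^*\|_q\lesssim\sigma(Q_0)^{1/q}$, and so $\theta_{Q_0}|b_{Q_0}|\lesssim y^*_{Q_0}\lesssim1$. The functions $v_k=\sum_{Q\in\D_k,\,Q\subset Q_0}\theta_Qb_Q\one_Q$ form a $\sigma$-martingale on $Q_0$. Let $h$ be supported in $Q_0$ and constant on the cubes of $\D_k$, and let $h_Q^\omega$ be its $\omega$-averages. Orthogonality in $L^2(\omega)$ and \eqref{mart} give
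\begin{align*}
\Big|\int v_kh\,d\sigma\Big|&=\Big|b_{Q_0}h^\omega_{Q_0}\omega(Q_0)+\sum_{Q\subsetneq Q_0}(b_Q-b_{\hat Q})(h^\omega_Q-h^\omega_{\hat Q})\omega(Q)\Big|\\
&\lesssim|h_{Q_0}^\omega|\,\sigma(Q_0)+\int Y^*\Big(\sum_{Q\subsetneq Q_0}|h^\omega_Q-h^\omega_{\hat Q}|^2\one_Q\Big)^{1/2}d\sigma .
\end{align*}
The condition $\omega\in RH_q$ says that $d\sigma/d\omega$ is an $A_{q'}$ weight for the doubling measure $\omega$. Hence the $\omega$-average and the $\omega$-martingale square function are bounded on $L^{q'}(\sigma)$, by the weighted dyadic square function inequality (see \cite{GW}). The right side is therefore $\lesssim\sigma(Q_0)^{1/q}\|h\|_{q'}$. By duality and Doob's inequality, $\|\sup_k|v_k|\|_q\lesssim\sigma(Q_0)^{1/q}$.

Finally, $B(x,\ell(Q))\subset\frac12B'_Q$ for $x\in Q$. So \eqref{size} and \eqref{mart} show that $\M^{\ell(Q_0)}\nabla u\lesssim1+\sup_k|v_k|+Y^*$ on $Q_0$.
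\end{proof}

\begin{proposition}\label{suff}
If {\rm(C)} holds and $\omega\in RH_p$, then $(R)_p$ holds.
\end{proposition}

\begin{proof}
Choose $q>p$ with $\omega\in RH_q$. By Lemma \ref{atoms} it suffices to prove \eqref{mol}. Cover $\Sigma_j$ by boundedly many cubes $Q_0$ with $\ell(Q_0)\approx2^jr$, small enough that $4B_{Q_0}$ has radius at most $2^{j-3}r$. For $j\le3$, the energy estimate gives $\|\nabla u\|_{2B_{Q_0}}\lesssim1$. For $j>3$ the datum vanishes on $4B_{Q_0}$, and \eqref{decay} with Caccioppoli's inequality gives $\|\nabla u\|_{2B_{Q_0}}\lesssim2^{-j(d+\alpha)}$. Proposition \ref{local}, applied to $c2^{j(d+\alpha)}u$, controls the part of $\Nt(\nabla u)$ coming from points with $\delta(X)\le\ell(Q_0)/3$. At the other points the averages of $\nabla u$ are $O(2^{-j(d+\alpha)})$, by \eqref{decay} and the interior Caccioppoli inequality.
\end{proof}

Propositions \ref{Ainf} and \ref{suff} prove that (a) implies (b).

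\section{Proof of Theorem \ref{main}: the condition is necessary}\label{s4}

For $S\in\D$ write $\M_S=\M^{2K\ell(S)}$. The following stopping time argument builds slowly varying families out of local solutions.

\begin{lemma}\label{stop}
Let $\omega\in A_\infty$. Suppose that for every $S\in\D$ we are given a solution $u_S$ in $\Omega\cap4B_S$ with
\begin{equation}\label{test}
\int_{2B_S}\M_S(\nabla u_S)\,d\sigma\lesssim\sigma(S).
\end{equation}
Then there is an exceptional family of cubes, called tops, such that most $Q$ lie in a top and the smallest top $S(Q)$ containing $Q$ has these properties: $\theta_Q\gtrsim\theta_{S(Q)}$; the family $\nabla u_{S(Q)}$ is slowly varying; and $A\nabla u_{S(Q)}\sF c_Qm_Q$ for some slowly varying numbers $c_Q$.
\end{lemma}

\begin{proof}
If $\Omega$ is bounded, the first tops are the cubes of the top generation. Otherwise fix $x_0\in\dom$. The cubes with $x_0\in B_Q$ are exceptional, and we take the maximal cubes among the others as the first tops.

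Given a top $S$, consider the closed set $Z=\{x\in\overline S:\M_S(\nabla u_S)(x)\le H\}$. The next tops are the maximal $Q\subset S$ such that $Q\cap Z=\emptyset$ or $\theta_Q<\theta_S/H$. By \eqref{test} and $A_\infty$, for a fixed large $H$ they cover at most half of $S$. So the tops are exceptional. If $S(Q)=S$, then $Q$ meets $Z$, and hence $\|\nabla u_S\|_Q\lesssim1$. This proves the first two properties. Since the tops are exceptional, it suffices to prove the third on each tree $\{Q:S(Q)=S\}$, with uniform constants.

By Lemma \ref{flux}(a), $\nu=\nu_{A\nabla u_S}$ has an integrable density in $2B_S$, which is bounded on $Z$. Take a Whitney cover of $\dom\setminus Z$ by balls $B_i=B(x_i,r_i)$ with $r_i=c\dist(x_i,Z)$. Choose $c$ so small that the balls $C_1B_i$ have bounded overlap, and let $\eta_i$ be an associated Lipschitz partition of unity. If $B_i$ meets $B_Q$ for some $Q$ in the tree, then $B_i\subset2B_Q$. Also $B_i$ lies in a ball centered on $Z$ whose radius is comparable to $r_i$ and at most $2K\ell(S)$, so $\|\nabla u_S\|_{B_i}\lesssim1$. For these $i$ the numbers $t_i=\langle\nu,\eta_i\rangle/\int\eta_i\,d\sigma$ are bounded. In $B_S$ we may therefore write
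$$\nu=h\sigma+\sum_i\eta_i(\nu-t_i\sigma),\qquad\|h\|_\infty\lesssim1 .$$
Each term of the sum annihilates constants, so \eqref{poinc} gives
$$|\langle\nu-t_i\sigma,\eta_i\varphi\rangle|=|\langle\nu-t_i\sigma,\eta_i(\varphi-\varphi_{B_i})\rangle|\lesssim r_i^{n/2}\|\nabla\varphi\|_{L^2(\Omega\cap C_1B_i)} .$$
Thus $[\nu-h\sigma]_Q^2\lesssim\sum_{B_i\cap B_Q\ne\emptyset}(r_i/\ell(Q))^n$ on the tree. For $R$ in the tree it follows that
$$\sum_{Q\subset R,\ S(Q)=S}[\nu-h\sigma]_Q^2\,\sigma(Q)\lesssim\sum_{B_i\subset2B_R}r_i^d\lesssim\sigma(R).$$
By Lemmas \ref{flux}(b) and \ref{geom}(a), we can take $c_Q=h_Q$.
\end{proof}

\begin{lemma}\label{normal}
If $\omega\in A_\infty$, then $m_Q$ has a corrector $V_Q$.
\end{lemma}

\begin{proof}
By \eqref{CFMS}, the reverse H\"older inequality and the maximal theorem, $u_S=g/\theta_S$ satisfies \eqref{test}. Lemma \ref{stop} shows that $[\omega/\theta_{S(Q)}-c_Q\sigma]_Q$ is Carleson. Testing with $\eta_Q$ and using $\theta_Q\gtrsim\theta_{S(Q)}$, we get $c_Q\gtrsim1$ for most $Q$. Put $V_Q=\nabla g/(c_Q\theta_{S(Q)})$. This family is slowly varying, $V_Q\sg0\sg m_Q$, and $AV_Q\sF m_Q$.
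\end{proof}

Now assume $(R)_p$. Let $u$ be the solution with a $1$-Lipschitz datum supported in $CB_S$. By \eqref{moser} and Fubini's theorem, $\M_S(\nabla u)\lesssim1+M(\Nt(\nabla u))$. Taking $G=\one_{CB_S}$ in \eqref{haj}, we obtain
\begin{equation}\label{Lp}
\int_{2B_S}\M_S(\nabla u)^p\,d\sigma\lesssim\sigma(S).
\end{equation}

First take the datum $(\ell(S)-|X-x_1|)_+$, where $x_1\in\dom\setminus2B_S$ and $|x_1-x_S|\approx\ell(S)$. By Harnack's inequality and the comparison principle, $u\approx g/\theta_S$ in $\Omega\cap B'_S$. By \eqref{pos} and Lemma \ref{flux}(a), $\omega\lesssim\theta_S\M_S(\nabla u)\,\sigma$ on $S$. So \eqref{Lp} gives $\omega\in RH_p$, as in \cite{KP93}.

Next let $f$ be any $1$-Lipschitz function on $\R^n$. Multiply $f-f(x_S)$ by a cutoff equal to $1$ on $4B_S$, solve with this datum, and add back $f(x_S)$. By \eqref{Lp},
\begin{equation}\label{uS}
\text{there are solutions $u_S$ satisfying \eqref{test} with $u_S=f$ on $\dom\cap4B_S$.}
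\end{equation}
Apply this with $f=\xi\cdot X$, $|\xi|=1$, and take $S(Q)$ and $c_Q$ from Lemma \ref{stop}. The family
$$E_Q=\nabla u_{S(Q)}+(\xi\cdot\mathbf N_Q-c_Q)V_Q$$
is slowly varying. It satisfies $E_Q\sg\xi$ and $AE_Q\sF(\xi\cdot\mathbf N_Q)m_Q\sF\xi$. Hence (b) implies (a).

We have also shown that, under (C), $(R)_p$ is equivalent to $\omega\in RH_p$, and so to $(D)_{p'}$ for $\LL^*$. This proves the first part of Theorem \ref{main}. In particular, (C) does not depend on the choice of $\D$ or of the large constant $K$.

\section{The Neumann problem when $n=2$}\label{s5}

Let $\Omega$ be as in the second part of Theorem \ref{main}. Let $J$ be rotation by $\pi/2$ and let $\tilde A=A^t/\det A$. Then $\tilde AJA=J$, the map $A\mapsto\tilde A$ is an involution, and the adjoint of $\tilde\LL=\div(\tilde A\nabla\cdot)$ is $\LL_1$. As in \cite{KR}, the relation $\nabla\tilde u=JA\nabla u$ pairs energy solutions of $\LL$ with those of $\tilde\LL$. The conormal derivative of $u$ is, up to sign, the tangential derivative of $\tilde u$. Therefore
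\begin{equation}\label{conj}
(N)_p\text{ for }\LL\quad\Longleftrightarrow\quad(R)_p\text{ for }\tilde\LL .
\end{equation}

The new point is that (C) is invariant under this conjugation. Extension by zero shows that $J\G_Q\subset\F_Q$. Conversely, if $F\in\F_Q$, its extension by zero is divergence free in $B_Q$. So $JF=\nabla w$ with $w\in W^{1,2}(B_Q)$ locally constant outside $\overline\Omega$. For a constant $C_2$ depending on the bi-Lipschitz map, the set $C_2^{-1}B_Q\setminus\overline\Omega$ lies in one component of $B_Q\setminus\overline\Omega$. After subtracting a constant, $w$ thus vanishes on $\dom\cap C_2^{-1}B_Q$. So $J$ exchanges the two spaces, at the cost of passing from the parameter $C_2K$ to $K$. Now
$$JAE_Q-J\xi_Q=J(AE_Q-\xi_Q),\qquad\tilde A(JAE_Q)-J\xi_Q=J(E_Q-\xi_Q).$$
Hence, if $E_Q$ is an $A$-corrector for $\xi_Q$ with parameter $C_2K$, then $JAE_Q$ is an $\tilde A$-corrector for $J\xi_Q$ with parameter $K$.

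Since (C) is independent of $K$, it holds for $A$ if and only if it holds for $\tilde A$. The first part of Theorem \ref{main} and \eqref{conj} now show that (a) is equivalent to (c), that (a) implies (d), and that the Neumann range is as stated.

Finally assume (d). We apply Lemma \ref{normal} to both operators, with parameter $C_2K$, and obtain an $A$-corrector $V_Q$ and an $\tilde A$-corrector $\tilde V_Q$ for $m_Q$. Then $J\tilde A\tilde V_Q$ is an $A$-corrector for $Jm_Q$. As $|m_Q|\approx1$ for most $Q$, the family
$$E_Q=|m_Q|^{-2}\big((\xi\cdot m_Q)V_Q+(\xi\cdot Jm_Q)J\tilde A\tilde V_Q\big)$$
is a corrector for $\xi$. So (a) holds, and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{explicit}: constant correctors}\label{s6}

The hypothesis on \eqref{gam} says that $A\xi\sF A_Q\xi$ for all $\xi$. Put $v_Q=A_Q^t\mathbf N_Q$. By Lemma \ref{flux}(b) there is a Carleson sequence $\beta$ with
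$$[\nu_{A\xi}-(v_Q\cdot\xi)\sigma]_Q\le\beta_Q|\xi|,\qquad\xi\in\R^n .$$
Testing this for $Q$ and $\hat Q$ with $\eta_Q$ shows that $v_Q$ is slowly varying. Testing it for $\xi=n_Q$ with the bump of Lemma \ref{geom}(b) shows that $v_Q\cdot n_Q\gtrsim1$ for most $Q$. Thus the constant vectors
$$E_Q=\xi+\frac{(\mathbf N_Q-v_Q)\cdot\xi}{v_Q\cdot n_Q}\,n_Q$$
are slowly varying, and $E_Q\sg\xi$. Since $v_Q\cdot E_Q=\mathbf N_Q\cdot\xi$, we also have $AE_Q\sF(\mathbf N_Q\cdot\xi)m_Q\sF\xi$. This is (C).

The hypothesis on \eqref{gam} is preserved by sums, so it remains to check it for each matrix in \eqref{sum}. If $F$ is a column of $A_0$, then $\nu_F=h\sigma$ with $h$ bounded, by Lemma \ref{flux}(a). Hence $F\sF h_Qm_Q$, and we use $h_Qm_Q$ as the corresponding column of the constant matrix.

For $A_1$, let $A_{1,Q}$ be its average on a Whitney cube containing a corkscrew point for $Q$. Let $\beta_R^2\sigma(R)$ be the mass that the measure \eqref{wDKP} for $A_1$ gives to
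$$\{X\in\Omega:\ \delta(X)\ge\ell(R)/C,\ |X-x_R|\le C\ell(R)\},$$
with $C$ large. These sets have bounded overlap, so $\beta$ is Carleson. Let $W$ meet $B_Q$. Join $W$ by Harnack chains to the corkscrew points of $Q(W)$, of its successive ancestors, and finally of $Q$. For most $Q$ this gives
$$\Big(\fint_W|A_1-A_{1,Q}|^2\Big)^{1/2}\lesssim\beta_Q+\sum_{P:\,Q(W)\subset P\prec Q}\beta_P .$$
Therefore $\|A_1-A_{1,Q}\|_Q\lesssim\beta_Q^\#$. Lemma \ref{chain} and the Cauchy--Schwarz inequality complete the proof.\qed

\section{Regularity problem in domains without Harnack chains}\label{s7}

We prove Theorem \ref{UR} by gluing solutions from chord-arc subdomains. Call a family of Whitney cubes \emph{sparse} if $\sum_{W\subset B}(\diam W)^d\lesssim r^d$ for every ball $B$ of radius $r$ centered on the boundary, the sum being over the family. Adding a bounded number of layers of neighbors preserves sparseness.

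We use the following observation twice. Suppose an exceptional family of tops contains the top generation, and let $S(W)$ be the smallest top containing $Q(W)$. Then
\begin{equation}\label{edge}
\{W:\ S(W)\ne S(W')\text{ for some $W'$ touching }W\}\quad\text{is sparse.}
\end{equation}
Indeed, let $S$ be the smaller of the two tops. Either $\ell(S)\approx\diam W$, or one of $Q(W),Q(W')$ lies in $S$ and the other is disjoint from $S$. By \eqref{thin}, each $S$ contributes $O(\sigma(S))$. This handles the tops with $\ell(S)\lesssim r$. For larger tops, $Q(W)$ and $Q(W')$ have different ancestors of size comparable to $r$, and we apply \eqref{thin} to these.

\begin{lemma}\label{approx}
Let $\Omega$ and $A$ be as in Theorem \ref{UR}, and let $f$ be $1$-Lipschitz on $\R^n$. There is $v\in W^{1,2}(\Omega)$ such that $|v-f|\lesssim\delta$, $\fint_W|\nabla v|^2\lesssim1$ for all $W$, and $\LL v=0$ near every $W$ outside a sparse family.
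\end{lemma}

\begin{proof}
Suppose first that $\Omega$ is chord-arc. By Theorems \ref{main} and \ref{explicit}, $(R)_q$ holds for some $q>1$, with controlled constants. Apply Lemma \ref{stop} to the solutions in \eqref{uS}, and put $v=\sum_W\psi_Wu_{S(W)}$, using $f$ in place of $u_{S(W)}$ when $Q(W)$ is undefined. Since $\|\nabla u_{S(W)}\|_{Q(W)}\lesssim1$, \eqref{moser} gives $|u_{S(W)}-f|\lesssim\delta$ on $W^*$. The two bounds for $v$ follow, and \eqref{edge} gives the last assertion.

In general we use the bilateral corona decomposition of \cite[Lemmas 2.2 and 3.24]{HMM}. It splits $\D$ into an exceptional family of bad cubes and disjoint trees whose top cubes are exceptional. A tree contains all the cubes between any of its members and its top. With each tree come two disjoint chord-arc domains in $\R^n\setminus\dom$, with uniform constants and diameters comparable to the size of the top. The parameters can be chosen so that, if $Q(W)$ is in the tree, one of these domains, $U(W)$, contains $B(X,\frac9{10}\delta(X))$ for all $X\in W$. Being connected, $U(W)$ lies in $\Omega$. We count the bad cubes as tops, so that \eqref{edge} applies.

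Fix $U$ among the domains $U(W)$. Let $\psi$ be the sum of the $\psi_{W'}$ over the cubes $W'$ at most two steps away from some $W$ with $U(W)=U$. Then $\psi=1$ on each such $W^*$, and $\dist(\cdot,\partial U)\approx\delta$ on the support of $\psi$. By \eqref{edge}, $\nabla\psi$ is supported on a sparse family. In $U$ define
$$A_U=A_0+\psi A_1+(1-\psi)(1+\|A_0\|_\infty)I .$$
This is a convex combination of two uniformly elliptic matrices. Moreover $A_U-A_0$ satisfies \eqref{wDKP} in $U$, uniformly. Indeed, its mean oscillation vanishes on Whitney balls of $U$ that miss the support of $\psi$. On the other balls the two distances are comparable, and the oscillation is controlled by that of $A_1$ plus the indicator of a sparse family.

The first case therefore gives a function $v_U$ for $A_U$ in $U$. Put $v=\sum_W\psi_Wv_{U(W)}$, using $f$ when $U(W)$ is undefined. The two bounds are inherited. The equation $\LL v=0$ holds near $W$ unless $W$ is within a bounded number of steps of a cube of one of three kinds: a cube in \eqref{edge}; a cube without an assigned domain; or a cube $W'$ meeting the sparse family of $v_{U(W')}$. The first two kinds are sparse. For the third, fix a boundary ball $B$ of radius $r$. Trees with tops $S$ of size $\lesssim r$ contribute $O(\sigma(S))$ each, hence $O(r^d)$ in total. Any other tree that contributes contains a cube of size comparable to $r$ near $B$. There are boundedly many of those, and each contributes $O(r^d)$.
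\end{proof}

\noindent\emph{Proof of Theorem \ref{UR}.} Dirichlet solvability self-improves, by Gehring's lemma, so $(D)_{q'}$ holds for $\LL^*$ with some $q>p$. In \cite{MPT} this is shown, for every real elliptic operator in such a domain, to imply the following Poisson--Regularity estimate. If $w\in W^{1,2}_0(\Omega)$ solves $\LL w=H+\div\Phi$, then
\begin{equation}\label{PR}
\|\Nt(\nabla w)\|_q\lesssim\|\mathcal C(|H|+|\Phi|/\delta)\|_q,
\end{equation}
where
$$\mathcal C(F)(x)=\sup_{r>0}r^{-d}\int_{\Omega\cap B(x,r)}\Big(\fint_{B(X,\delta(X)/2)}|F|^2\Big)^{1/2}dX .$$
By truncation and Hardy's inequality, \eqref{PR} extends from bounded compactly supported data to all data with $\delta H,\Phi\in L^2$. We use it to verify \eqref{mol}.

Let $f$ be an atom on $\Delta=\Delta(x_0,r)$, let $u$ be the corresponding solution, and take $v$ from Lemma \ref{approx}. Let $\zeta$ be a cutoff equal to $1$ on $B(x_0,r)$ and supported in $B(x_0,2r)$. Then $|v|\lesssim\delta$ where $\nabla\zeta\neq0$. Let $\chi$ be a sum of $\psi_W$ over a sparse family, equal to $1$ near the support of $\LL v$. The function $w=\zeta v-u$ belongs to $W_0^{1,2}(\Omega)$, and
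$$\LL w=\div\big(vA\nabla\zeta+\zeta\chi A\nabla v\big)+A\nabla v\cdot\nabla(\zeta-\zeta\chi).$$
For these data the Whitney averages of $|H|+|\Phi|/\delta$ vanish outside $B(x_0,Cr)$. They are $O(1/\delta)$ on a sparse family and $O(1/r)$ elsewhere. Thus $\mathcal C(|H|+|\Phi|/\delta)\lesssim M\one_\Delta$. Also $\Nt(\nabla(\zeta v))\lesssim\one_{C\Delta}$. By \eqref{PR}, $\|\Nt(\nabla u)\|_q\lesssim r^{d/q}$, which gives \eqref{mol} for $j\le10$.

For $j>10$ let $R=2^jr$. Let $\zeta$ now equal $1$ where $R/4\le|X-x_0|\le2R$, and be supported where $R/8\le|X-x_0|\le4R$. Then $w=\zeta u\in W^{1,2}_0(\Omega)$ solves
$$\LL w=\div(uA\nabla\zeta)+A\nabla u\cdot\nabla\zeta .$$
By \eqref{decay}, boundary H\"older continuity and Caccioppoli's inequality, the Whitney averages of $|H|+|\Phi|/\delta$ are $\lesssim2^{-j(d+\alpha)}\delta^{\alpha-1}R^{-\alpha}$. They vanish outside $B(x_0,CR)$. So \eqref{PR} gives $\|\Nt(\nabla w)\|_q\lesssim2^{-j(d+\alpha)}R^{d/q}$. On $\Sigma_j$ this controls the part of $\Nt(\nabla u)$ coming from points with $\delta(X)\le R/10$. The rest is $O(2^{-j(d+\alpha)})$ by \eqref{decay} and the interior Caccioppoli inequality. Hence \eqref{mol} holds, and Lemma \ref{atoms} gives $(R)_p$.\qed

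\end{document}
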